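\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage}
\newcommand{\dE}{\mathbb{E}}\newcommand{\dP}{\mathbb{P}}\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\dR}{\mathbb{R}}\newcommand{\dC}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}\newcommand{\cC}{\mathcal{C}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}\newcommand{\cV}{\mathcal{V}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\Ima}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{op}[theorem]{Question}
\numberwithin{equation}{section}

\title{Localization in supercritical quantum percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the adjacency operator of bond percolation on $\dZ^d$. On the cubic lattice, and in every dimension $d\ge2$, we prove that there is an interval of supercritical parameters in which the whole spectrum is localized: the operator has a basis of exponentially decaying eigenfunctions, and wave packets do not spread. The quantum percolation threshold is therefore strictly larger than the classical one. The proof needs neither a Wegner estimate nor unique continuation. Its only input on critical behaviour is a polynomial upper bound on the one-arm probability.
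\end{abstract}

\section{Introduction}

A random walk on an infinite percolation cluster travels arbitrarily far. We show that a quantum particle does not, if the cluster is only slightly supercritical. The problem belongs both to percolation theory and to the theory of random Schr\"odinger operators, and we describe it from both sides.

\subsection{Percolation on Euclidean lattices}

Keep each edge of $\dZ^d$ independently with probability $p$, and let $A$ be the adjacency operator of the resulting graph. This model goes back to de Gennes, Lafore and Millot \cite{GLM}. Let $p_c$ be the percolation threshold, and define the \emph{quantum percolation threshold} by
\[
p_q=\inf\{p:\ A\text{ has some continuous spectrum with positive probability}\}.
\]
Clearly $p_c\le p_q\le1$. Physicists have long predicted that the first inequality is strict \cite{SAH}; see \cite{SF} for numerical evidence.

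Write $|x|$ for the supremum norm and $\Lambda_r(x)=\{y:|y-x|\le r\}$. Let $\mu_{x,y}=\langle\delta_x,\mathbf 1_{\cdot}(A)\delta_y\rangle$, and let $Q(x,y)=|\mu_{x,y}|(\dR)\le1$ be its total variation.

\begin{theorem}\label{th:main}
Let $d\ge2$. There exist $p_*>p_c$ and $c>0$ such that, for every $p\in[p_c,p_*]$ and every $M$, there is a constant $C$ with
\[
\dP\big(Q(x,y)>e^{-c|x-y|}\big)\le C|x-y|^{-M}\qquad\text{for all }x\ne y .
\]
\end{theorem}

\begin{corollary}\label{cor:main}
Let $d\ge2$ and $p\in[p_c,p_*]$.
\begin{enumerate}[(i)]
\item Almost surely, $\ell^2(\dZ^d)$ has an orthonormal basis of exponentially decaying eigenfunctions of $A$. In particular $p_c<p_q$.
\item For every $M>0$, we have $\dE\sup_{\tau\in\dR}\sum_x|x|^M|\langle\delta_x,e^{-i\tau A}\delta_0\rangle|^2<\infty$.
\end{enumerate}
\end{corollary}

No energy is excluded, and no random potential is added. The case of main interest is $d=3$. There, as in all dimensions $3\le d\le10$, neither planarity nor the lace expansion is available. Our proof is the same in all dimensions.

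The infinite cluster carries finitely supported eigenfunctions \cite{KE,CCFST}, whose eigenvalues lie in a fixed countable set. These do not explain the corollary. Indeed, Bordenave, Sen and Vir\'ag \cite{BSV} proved that on $\dZ^2$ the expected spectral measure has a continuous part for all $p>p_c$. For $p\le p_*$ we find that this part is made of eigenvalues of localized states with infinite support.

\subsection{Critical percolation}

Let $\pi(r)$ be the probability, at $p_c$, that the cluster of the origin contains a vertex at distance at least $r$. We use the following result: \emph{for each $d\ge2$ there are $C$ and $\alpha\in(0,1)$ such that}
\begin{equation}\label{eq:arm}
\pi(r)\le Cr^{-\alpha}\qquad(r\ge1).
\end{equation}
For $d=2$ this is classical \cite[Chapter 11]{G}, and for $d\ge11$ it follows from \cite{KN,FH}. For $3\le d\le10$ it is the main result of the recent preprint \cite{arm}, which we use as a black box. What is proved below is that \eqref{eq:arm} in a given dimension implies Theorem \ref{th:main} in that dimension.

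\subsection{Trees and random Schr\"odinger operators}

The closest earlier result is due to Becker and Oltman \cite{BO}. For percolation on regular trees, they prove that there is no absolutely continuous spectrum slightly above $p_c$. Such spectrum does appear for $p$ close to $1$ \cite{B}. Their argument rests on the resolvent recursion of the tree, and it does not give pure point spectrum.

For Bernoulli potentials, localization near a spectral edge was obtained by Bourgain and Kenig \cite{BK} in the continuum, and in \cite{DS,LZ,LLZ} on lattices. These proofs rely on quantitative unique continuation, which is false on a percolation cluster. Imbrie \cite{I} treats strong potentials taking many values, by using the randomness of successive layers around a resonance. Our Lemma \ref{le:tuning} is in the same spirit.

\subsection{Two tools}

The first tool, in Section \ref{sec:rigid}, is a decomposition of the graph into \emph{rigid blocks} joined by weak couplings. Rigidity concerns only the values of a solution on the boundary of a block. Eigenfunctions hidden inside a block, which cause the atoms of the expected spectral measure, are then harmless. The weak couplings are supplied by small pieces of the cluster, built in Section \ref{sec:combs}.

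These pieces are far too rare to be useful one at a time. The second tool, in Section \ref{sec:perco}, shows that near $p_c$ every long path must run through many of them \emph{in series}. It combines the differential inequalities of Aizenman and Grimmett \cite{AG} with Menshikov's renewal argument \cite[Section 5.2]{G}.

Section \ref{sec:msa} builds rigid blocks on all scales, following the multiscale scheme of \cite{FS,vDK}. Section \ref{sec:proof} passes from one energy to all energies.

\subsection{Open questions}

For the Anderson model with uniform potential, the preprints \cite{O} give absolutely continuous spectrum at weak disorder for $d\ge3$, and pure point spectrum for $d=2$. Our method says nothing about the analogous questions here.

\begin{op}
Is $p_q<1$ for $d\ge3$? Is $p_q=1$ for $d=2$?
\end{op}

\begin{op}
Is the set of $p$ for which $A$ has pure point spectrum an interval?
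\end{op}

\section{Combs and gadgets}\label{sec:combs}

The \emph{comb} of a word $w\in\{0,1\}^k$ is a path $v_1,\dots,v_k$ with a leaf attached to each $v_i$ such that $w_i=1$. Let $A_w$ be its adjacency matrix. For $z\ne0$ set
\[
\varphi_0(x)=\frac1{z-x},\qquad\varphi_1(x)=\frac1{z-z^{-1}-x},\qquad\varphi_w=\varphi_{w_1}\circ\dots\circ\varphi_{w_k}.
\]
Eliminating the leaves gives a Jacobi matrix. By its continued fraction expansion, if $\varphi_w(0)\ne\infty$ then $G_w=(z-A_w)^{-1}$ exists, and
\begin{equation}\label{eq:comb}
G_w(v_1,v_1)=\varphi_w(0),\qquad G_w(v_1,v_k)^2=\varphi_w'(0).
\end{equation}

A \emph{regime} is a set $\cU\subset\dC$ with a function $\rho:\cU\to(0,1/2]$, of one of two kinds. Either $\cU=\{0<|z|\le\varepsilon\}$ and $\rho(z)=|z|$, or $\cU$ is a closed disc with real centre, not containing $0$, and $\rho=1/2$. We write $U$ for the set of real points of $\cU$ in the concentric disc of half the radius.

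\begin{lemma}\label{le:words}
There are an integer $C_0$ and finitely many regimes whose sets $U$ cover $[-2d,2d]\setminus\{0\}$, with the following property. Each regime has a compact set $I\subset\dC$ containing $0$, and two words $\mathsf u,\mathsf v$ of equal length and with equally many ones, such that for $z\in\cU$ and $w\in\{\mathsf u,\mathsf v\}$,
\[
\varphi_w(I)\subset I,\qquad\rho^{C_0}\le|\varphi_w'|\le\rho\ \text{ on }I,\qquad\operatorname{dist}(\varphi_{\mathsf u}(I),\varphi_{\mathsf v}(I))\ge\rho^{C_0}.
\]
In the regime around $0$ we have $\mathsf u=1001$.
\end{lemma}

\begin{proof}
Near $0$ take the closed unit disc for $I$, and $\mathsf u=1001$, $\mathsf v=0011$. We have $\varphi_1(x)=-z/(1+zx-z^2)$ and $\varphi_{00}(x)=(x-z)/(1+zx-z^2)$. Hence, uniformly on $I$, $\varphi_{\mathsf u}=-z+O(z^2)$ and $\varphi_{\mathsf v}=-2z+O(z^2)$, and both derivatives are $z^4(1+O(z))$.

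By compactness, it remains to treat a neighbourhood of a real $z\ne0$. Let $\mathcal S$ be the semigroup of all $\varphi_w$. The maps $\varphi_0^{-1}\varphi_1$ and $\varphi_1\varphi_0^{-1}$ are parabolic, with fixed points $\infty$ and $0$. (This pair also drives the argument of \cite{BO}.) So $\mathcal S$ is unbounded, and all orbits of $\mathcal S$ and of $\mathcal S^{-1}$ are infinite. In particular some sequence $g_j\in\mathcal S$ converges to a constant $x^+$, locally uniformly off a point $x^-$.

Choose $h_0,h_1,h\in\mathcal S$ such that $h_0x^+$ and $h_1x^+$ are finite and distinct, and $h^{-1}x^-\notin\{0,h_0x^+,h_1x^+\}$. Let $I$ be a union of small closed discs around these three points. For large $j$, the maps $h_0g_jh$ and $h_1g_jh$ send $I$ to disjoint subsets of its interior, with derivatives less than $1/2$ in modulus. These conditions are open in $z$. Take for $\mathsf u$ and $\mathsf v$ the two concatenations of the corresponding words.
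\end{proof}

We fix one regime until the end of Section \ref{sec:proof}. We also fix an integer $n$, large enough in terms of $d$. Until Section \ref{sec:proof}, the constants $C,c>0$ depend only on $d$. Put
\[
N=2^n,\qquad\kappa=(C_0+2)n,\qquad K=K(z)=\rho(z)^{-\kappa}\ge2^n.
\]
The \emph{side combs} are the combs of the $N$ concatenations of $n$ words from $\{\mathsf u,\mathsf v\}$. The \emph{barrier} is the comb of $\mathsf u^{4\kappa}$. Let $V=G_w(v_1,v_1)$ for a side comb, and $t=G_w(v_1,v_k)$ for the barrier. M\"obius maps satisfy $|\varphi(x)-\varphi(x')|^2=|\varphi'(x)\varphi'(x')||x-x'|^2$. So Lemma \ref{le:words} and \eqref{eq:comb} give, for $z\in\cU$ and the values $V,V'$ of two different side combs,
\begin{equation}\label{eq:gadget}
|V|\le K/2,\qquad|V-V'|\ge4/K,\qquad|t|\le K^{-2}.
\end{equation}

Partition $\dZ^d$ into equal cubic \emph{tiles} $B$ of side $Cn$, and let $B^\circ$ be the central cube of one third of that side. The tile contains a \emph{gadget} if the open edges meeting $B^\circ$ are exactly the following, in fixed positions:
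\begin{itemize}
\item a straight segment crossing $B^\circ$, including its two exit edges;
\item leaves which turn the part of this segment strictly between two vertices $q,\bar q$ into the barrier;
\item one side comb attached by its vertex $v_1$ to $q$, and another attached to $\bar q$.
\end{itemize}
All of this fits in a coordinate plane. We call $q,\bar q$ the \emph{ports}, and set $\bar{\bar q}=q$. The side comb at a port is its \emph{type}. One fixed exit edge is called the \emph{axis}. All side combs have the same number of edges. Hence, for every $p$, the types of the gadgets present are independent and uniform given everything else.

\section{The rigid block technique}\label{sec:rigid}

Suppose that some gadgets are declared to be \emph{switches}, by a rule that ignores the types. From now on, ports are ports of switches. Let $\cG$ be the $\sigma$-field of all the information except their types.

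The \emph{reduced graph}, with vertex set $\cV$, is obtained by deleting the barrier and side combs of each switch and joining its two ports by an edge. If $A\psi=z\psi$ with $z\in\cU$, then solving the equation on the deleted combs gives $H(z)\psi=0$ on $\cV$. Here $H(z)$ is the symmetric matrix with entry $1$ on the old edges, entry $t$ on the edges $q\bar q$, and diagonal $-z$, to which $V_q+\sigma_q$ is added at each port $q$. The term $V_q$ comes from the side comb. The term $\sigma_q$ comes from the barrier and does not depend on the types.

Let $\cC$ be a set of switches, called \emph{cuts}. Its \emph{blocks} are the components of the reduced graph after the edges $q\bar q$ of the cuts are removed. For a block $T$, let $\partial T$ be the set of ports of cuts that lie in $T$. Let $H_T$ be the restriction of $H(z)$ to $T$, without the entries $t$ of the cuts. Write $\|\psi\|_{\partial T}=\max_{\partial T}|\psi|$.

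\begin{definition}
A block $T$ is \textbf{rigid} at $z$ if it is finite and $\|\psi\|_{\partial T}\le K\|f\|_\infty$ whenever $H_T\psi=f$ with $f$ supported on $\partial T$.
\end{definition}

The matrix $H_T$ may be singular, and nothing is required of $\psi$ away from $\partial T$.

\paragraph{Ascents.} Let $S$ be a rigid block, and suppose that $H(z)\psi=0$ and $\|\psi\|_{\partial S}>0$. Then $H_S\psi$ equals $-t\psi(\bar q)$ at $q\in\partial S$ and vanishes elsewhere. By rigidity and \eqref{eq:gadget},
\begin{equation}\label{eq:ascent}
|\psi(\bar q)|\ge K\|\psi\|_{\partial S}\qquad\text{for some }q\in\partial S.
\end{equation}
We may repeat this with the block of $\bar q$, for as long as the blocks we meet are rigid. These blocks are distinct, so a self-avoiding path runs through them in order. We call it an \emph{ascent}. Each time it crosses a cut, the value of $|\psi|$ at the port of arrival is at least $K$ times the previous such value.

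Ascents also exist inside a finite non-rigid block $T$ of a smaller set of cuts. Choose $\psi$ on $T$ such that
\begin{equation}\label{eq:witness}
H_T\psi=f,\qquad\operatorname{supp}f\subset\partial T,\qquad\|\psi\|_{\partial T}=1,\qquad\|f\|_\infty<1/K.
\end{equation}
If $S\subset T$ is rigid and $\|\psi\|_{\partial S}\ge1$, then $f$ is too small to account for $\|\psi\|_{\partial S}$. So \eqref{eq:ascent} holds with $q\notin\partial T$. Thus an ascent from a port of $\partial T$ where $|\psi|=1$ stays in $T$, and it must end in a non-rigid sub-block.

\paragraph{Long ascents are unlikely.} The next lemma replaces the Wegner estimate.

\begin{lemma}\label{le:tuning}
Let $T$ be a finite block and let $q_1,\dots,q_j$ be distinct ports in $T$. Fix the types of all other ports. There is at most one choice of the types of $q_1,\dots,q_j$ for which some $\psi$ satisfies \eqref{eq:witness} and
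\[
|\psi(q_1)|^2>|\partial T|,\qquad|\psi(q_{i+1})|\ge K|\psi(q_i)|\quad(1\le i<j).
\]
\end{lemma}

\begin{proof}
Suppose that two choices $V,V'$ have solutions $\psi,\psi'$, with right-hand sides $f,f'$. Since $H_T$ is symmetric,
\begin{equation}\label{eq:green}
\sum_i(V_{q_i}-V'_{q_i})\psi(q_i)\psi'(q_i)=\sum_{q\in\partial T}\big(f(q)\psi'(q)-f'(q)\psi(q)\big).
\end{equation}
The right side has modulus at most $2|\partial T|/K$. Let $i$ be the last index at which the types differ. By \eqref{eq:gadget}, the left side has modulus at least
\[
\Big(\frac4K-K\sum_{s\ge1}K^{-2s}\Big)|\psi(q_i)\psi'(q_i)|>\frac2K|\partial T|.\qedhere
\]
\end{proof}

\section{Near-critical bond percolation on $\dZ^d$}\label{sec:perco}

We now choose the switches. Put $J=60n^{d+1}$. A length $\ell$, larger than the side of a tile, will be chosen below.

An \emph{index} is a pair $(e,e')$ of oriented edges, in the positions of the axes of two tiles, with $e'\subset\Lambda_\ell(e)$. We locate it at $e$. Let $W$ be the cluster of the head of $e$ once $e$ and $e'$ are removed. The index \emph{bounds a strand} $W$ if:
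\begin{itemize}
\item both tiles contain gadgets;
\item $W$ contains the tail of $e'$, but neither the tail of $e$ nor the head of $e'$;
\item every tile meeting $W$ lies in $\Lambda_\ell(e)$;
\item the axes of at least $J$ other gadgets each separate $e$ from $e'$ in $W$.
\end{itemize}
Thus a strand is joined to the rest of the graph only by $e$ and $e'$.

\emph{Mark} each index independently with probability $\ell^{-2d}$. A strand is a \emph{link} if its index is marked and no other index within distance $10\ell$ is marked. Links are disjoint. The first $J$ separating gadgets of each link are the switches; this rule ignores the types. A path \emph{traverses} a link if it enters through one of $e,e'$ and leaves through the other.

\begin{proposition}\label{pr:links}
There are $\ell$ and $L_0$ with $\ell^2\le L_0\le e^{Cn^d}$, and there is $p_*>p_c$, such that the following holds for $p\in[p_c,p_*]$ and $x\in\dZ^d$. With probability at least $1-\frac13L_0^{-10d}$, every open self-avoiding path in $\Lambda_{L_0}(x)$ whose ends are at distance at least $L_0/100$ traverses a link.
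\end{proposition}

The point is that $\log L_0$ is much smaller than $J$.

\begin{proof}
Declare each index \emph{active} independently with probability $s\le s_0=\ell^{-2d}$. Let $\omega'$ be the graph obtained by deleting the edge $e$ of each link with an active index. We work on a large torus made of tiles, with $p\in[p_c/2,p_c]$. Fix two vertices $x,y$ and let $F(p,s)=\dP(x\leftrightarrow y\text{ in }\omega')$.

Call a variable \emph{pivotal} if changing it changes the occurrence of this event. Let $X$ be the expected number of pivotal edges, and $Y$ that of pivotal activation variables. By Russo's formula, $\partial_pF\le X$ and $\partial_sF=-Y$. We will prove that
\begin{equation}\label{eq:diff}
X\le\Gamma\,(Y+F),\qquad\Gamma=e^{Cn^d}.
\end{equation}

An edge is \emph{$R$-calm} if no index within distance $R$ of it is active. If $e$ is $29\ell$-calm, then no edge within $3\ell$ of $e$ is deleted. Moreover, neither these edges nor the marks within $11\ell$ of $e$ influence any deletion. A \emph{bridge} is an edge of $\omega'$ that separates $x$ from $y$; bridges are ordered and oriented from $x$ to $y$. A bridge is \emph{tame} if it is $30\ell$-calm and at distance more than $2\ell$ from $y$. Let $Z$ be the expected number of tame bridges that are axes of gadgets.

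\medskip\noindent\emph{Step 1: calm edges.}
Let $e$ be pivotal. Deactivate, one by one, the at most $C\ell^{2d}$ indices within $40\ell$ of $e$. Either $e$ is still pivotal at the end, or at some stage an activation variable is pivotal for one of the two states of $e$. Since $s\le\ell^{-2d}$, these changes alter probabilities by a bounded factor. Hence
\[
X\le C\ell^dY+C\sum_e\dP(e\text{ is pivotal and }40\ell\text{-calm}).
\]
The edges within $3\ell$ of $x$ or $y$ contribute at most $C\ell^dF$.

\medskip\noindent\emph{Step 2: inserting a gadget.}
Let $e$ be any other edge that is pivotal and $40\ell$-calm, and let $B$ be a tile that it meets. Close all edges meeting $B$. Now $x$ and $y$ lie in different clusters, which contain vertices $a,a'\notin B$ adjacent to vertices $b,b'\in B$.

We can arrange that $b\ne b'$. Indeed, if $a=b+\sigma$ and $a'=b+\sigma'$, then $a''=a'-\sigma$ is adjacent to $b-\sigma\in B$. If $a''$ is connected to $x$, use it in place of $a$. Otherwise open the edge $a'a''$ and use $a''$ in place of $a'$.

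Build a gadget in $B$. Since $B\setminus B^\circ$ is $2$-connected, it contains two disjoint paths joining $\{b,b'\}$ to the two ends of the segment of the gadget. Open these paths and the edges $ab$, $a'b'$. The axis is now a tame bridge. At most $Cn^d$ edges near $B$ were changed, so
\begin{equation}\label{eq:XZ}
X\le C\ell^d(Y+F)+\Gamma_0Z,
\end{equation}
where $\Gamma_0=e^{Cn^d}$ does not depend on $\ell$.

\medskip\noindent\emph{Step 3: bridges come in runs.}
Let $m=\lceil4(J+1)\Gamma_0\rceil$. Choose $r$, at least the side of a tile, such that $m\pi(r)\Gamma_0\le1/4$, and set $\ell=4mr$. By \eqref{eq:arm} we can do this with $\ell\le e^{Cn^d}$.

Call a tame bridge $e$ \emph{short} if it is followed by at least $m$ bridges, and the part of the cluster between $e$ and the $m$-th of them lies in $\Lambda_{\ell/2}(e)$. We claim that a tame bridge fails to be short with conditional probability at most $m\pi(r)$.

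Condition on the marks, the activations and the edges outside $\Lambda_{2\ell}(e)$. Inside this box, $\omega'$ is ordinary percolation. Suppose that we have revealed the cluster of $x$ up to a bridge with head $v\in\Lambda_{\ell/2}(e)$. The unexplored edges are then conditioned only on $v\leftrightarrow y$ off the revealed part. Consider the set of unexplored vertices that can be reached from $v$ without using the next bridge, if there is one. Suppose that it contains a vertex $v'$ with $|v'-v|\ge r$. No single edge separates $v$ from both $y$ and $v'$. By Menger's theorem there are edge-disjoint paths from $v$ to $y$ and from $v$ to $v'$. By the BK inequality, this has conditional probability at most $\pi(r)$. If it does not happen, the set does not contain $y$, so there is a next bridge, within distance $r$ of $v$. Iterating $m$ times proves the claim. Tame bridges are pivotal, so the expected number of those that are not short is at most $m\pi(r)X$.

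\medskip\noindent\emph{Step 4: counting.}
List the $29\ell$-calm bridges in order, and split the list into consecutive groups of $m$. The expected number of groups is at most $X/m+F$. The $m$ bridges after a short bridge are its $m$ successors in the list. So a short axis that is followed by fewer than $J+1$ axes among these $m$ bridges is one of the last $J+1$ axes of its group.

Every other short axis $e$ bounds a strand together with the $(J+1)$-th axis $e'$ that follows it among the bridges. This event is independent of the marks within $11\ell$ of $e$. With conditional probability at least $c\ell^{-2d}$ the strand is therefore a link, and then the activation of $(e,e')$ is pivotal. We obtain
\[
Z\le m\pi(r)X+(J+1)(X/m+F)+C\ell^{2d}Y.
\]
Together with \eqref{eq:XZ} and the choice of $m$ and $r$, this proves \eqref{eq:diff}.

\medskip\noindent\emph{Step 5: conclusion.}
Put $\eta=s_0/\Gamma\ge e^{-Cn^d}$. Along the line $p=p_c-(s_0-s)/\Gamma$, inequality \eqref{eq:diff} gives $dF/ds\le F$. Hence $F(p_c,s_0)\le3F(p_c-\eta,0)$.

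Let $g_p(R)$ be the probability that the origin is connected to $\ell^1$-distance $R$. Menshikov's inequality \cite[Section 5.2]{G} states that
\[
g_{p-\eta}(R)\le g_p(R)\exp\Big(\eta-\frac{\eta R}{\sum_{i=0}^Rg_p(i)}\Big).
\]
With \eqref{eq:arm}, it yields $F(p_c,s_0)\le C\exp(-c\eta|x-y|^\alpha)$.

Take $L_0=(\ell/\eta)^{4/\alpha}$. A self-avoiding path that traverses no link can meet links only in an initial and a final segment. If its ends are at distance at least $L_0/100$, it therefore contains a path of $\omega'$ whose ends are at distance at least $L_0/200$. At $p_c$, the probability that $\Lambda_{L_0}(x)$ contains such a path is at most $CL_0^{2d}\exp(-cL_0^{\alpha/2})<\frac13L_0^{-10d}$. The event in the proposition depends on finitely many variables, and there are finitely many $x$ modulo the tiling. So the bound persists for $p$ slightly larger than $p_c$.
\end{proof}

\section{Rigid blocks on all scales}\label{sec:msa}

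Fix $p\in[p_c,p_*]$ and $z\in\cU$. Paths are now self-avoiding paths of the reduced graph. Their steps have length at most $\ell$, and they become open paths when the barriers are put back. A switch is located at one of its ports.

\subsection{One link}

Let $g_1,\dots,g_J$ be the switches of a link, with ports $a_1,b_1,\dots,a_J,b_J$ in this order. For $i<j$, let $T_{ij}$ be the block between $g_i$ and $g_j$ when only these two are cut. Its boundary is $\{b_i,a_j\}$.

Call $a_j$ \emph{resonant} if, for some $i<j$, there is a solution of \eqref{eq:witness} on $T_{ij}$ with $|\psi(a_j)|=1$. Define resonance of $b_i$ symmetrically. A switch is \emph{clean} if neither of its ports is resonant. If $g_i$ and $g_j$ are clean, then $T_{ij}$ is rigid. A link is \emph{regular} if at most $J/10$ of its switches are not clean.

\begin{lemma}\label{le:regular}
Given $\cG$, a link is irregular with probability at most $N^{-J/30}$.
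\end{lemma}

\begin{proof}
Fix $i<j$ and the types of the ports before $a_j$. If two types of $a_j$ both admitted such a solution on $T_{ij}$, then \eqref{eq:green} would give $|V-V'|<4/K$, contrary to \eqref{eq:gadget}. So $a_j$ is resonant with conditional probability at most $J/N$, and this event does not involve the later ports. The same holds for the $b_i$, in the reverse order. The probability in question is thus at most $2\cdot2^J(J/N)^{J/20}\le N^{-J/30}$.
\end{proof}

\subsection{Construction of the cuts}

Let $L_{k+1}=L_k^{3/2}$. We define sets of cuts $\cC_0\supset\cC_1\supset\cdots$ and sets $\cB_k\subset\dZ^d$ of \emph{$k$-bad} points. The other points are \emph{$k$-good}. Conditions on the block of $x$ are void if $x\notin\cV$.

The set $\cC_0$ consists of the clean switches $g_i$ with $J/4<i\le3J/4$ in regular links. A point $x$ is $0$-bad if the event of Proposition \ref{pr:links} fails, or $\Lambda_{L_0}(x)$ meets an irregular link, or the $\cC_0$-block of $x$ is not rigid.

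Given stage $k$, partition $\dZ^d$ into cubes of side $\lceil L_k\rceil$. Let $\Omega_k$ be the union of the cubes at distance at most $10L_k$ from $\cB_k$; it lies within $11L_k$ of $\cB_k$. Let $\cC_{k+1}$ consist of the switches of $\cC_k$ located outside $\Omega_k$. A point $x$ is $(k+1)$-bad if
\begin{enumerate}[(a)]
\item $\cB_k\cap\Lambda_{L_{k+1}}(x)$ has diameter greater than $5L_k$, or
\item the $\cC_{k+1}$-block of $x$ is not rigid.
\end{enumerate}

\begin{lemma}\label{le:local}
The $\cC_k$-block of a $k$-good vertex $x$ is rigid and lies in $\Lambda_{L_k/100}(x)$. If (a) fails, the $\cC_{k+1}$-block of $x$ lies in $\Lambda_{28L_k}(x)$. The event $x\in\cB_k$ is determined by the edges and marks in $\Lambda_{2L_k}(x)$. Whether a switch belongs to $\cC_k$ is determined by those within distance $L_k$ of it.
\end{lemma}

\begin{proof}
For $k=0$, note that a path inside a block traverses no regular link. Now assume the first claim at stage $k$, and suppose that (a) fails. Then $\Omega_k\cap\Lambda_{100L_k}(x)$ has diameter at most $27L_k$. A vertex at distance more than $L_k/10$ from $\Omega_k$ is $k$-good, and its $\cC_k$-block is also a $\cC_{k+1}$-block. So the $\cC_{k+1}$-block of $x$ is either such a block or stays within $L_k/10$ of $\Omega_k$. In both cases it lies in $\Lambda_{28L_k}(x)$. The locality statements follow by induction.
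\end{proof}

A \emph{$0$-pattern at $x$} is a sequence of $J/3$ ports of one link contained in $\Lambda_{L_0}(x)$, listed in order along the link, in either direction. A \emph{$(k+1)$-pattern at $x$} is the concatenation of two disjoint $k$-patterns at points of $\Lambda_{L_{k+1}/2}(x)$. (Such binary trees are a standard device in renormalization; see \cite{R}.) A $k$-pattern at $x$ consists of $n_k=2^kJ/3$ ports in $\Lambda_{L_k}(x)$.

The set of patterns is $\cG$-measurable. The maximal number $\Pi_k$ of $k$-patterns at a point satisfies $\Pi_0\le2(3L_0)^d4^J$ and $\Pi_{k+1}\le(3L_{k+1})^{2d}\Pi_k^2$. Since $\log L_0\le CJ$,
\begin{equation}\label{eq:count}
\Pi_k\le e^{CJ2^k}.
\end{equation}

\begin{lemma}\label{le:paths}
\begin{enumerate}[(i)]
\item Let a path start at a $k$-good vertex $x$ and stop when it first reaches distance $L_k/2$ from $x$. Then the ports at which it arrives when crossing switches of $\cC_k$ contain a $k$-pattern at $x$ as a subsequence.
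\item Let $z,z'\in\cU$ and $\nu=1/(2L_0)$. Suppose that all vertices of a path are $k$-good for both $z$ and $z'$, and that its ends are at distance $R$. Then it crosses at least $\nu(R-L_k)$ switches of $\cC_k(z)\cap\cC_k(z')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $k=0$ the path traverses a regular link, which has at least $J/2-J/10$ cuts. At stage $k+1$, at least two of the radii $100L_k$, $200L_k$, $300L_k$ differ by more than $20L_k$ from $|u-x|$ for every $u\in\cB_k\cap\Lambda_{L_{k+1}}(x)$. Apply the induction hypothesis from the first vertices of the path beyond these two radii. The two patterns obtained are disjoint and lie outside $\Omega_k$.

(ii) We prove the bound with $\nu$ replaced by $\nu_k$, where $\nu_0=1/L_0$ and $\nu_{k+1}=\nu_k(1-146L_k/L_{k+1})$. Note that $\nu_k\ge\nu$. At stage $k$, split the path into segments, each ending when it first reaches distance $L_k/2$ from its start. Discard the last, incomplete segment.

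For $k=0$ there are at least $R/L_0-1$ segments. Each traverses a link that is regular for both energies, and this link has at least $J/2-2J/10>0$ common cuts.

At stage $k+1$, consider a segment with ends at distance $D\ge L_{k+1}/2$. For each energy, the $k$-bad points near it form a set of diameter at most $5L_k$. Take the $13L_k$-neighbourhoods of these two sets. Remove the part of the segment between its first and last visits to the neighbourhood it meets first, and then do the same for the other. At most three subpaths remain, with total displacement at least $D-70L_k$. They are $k$-good for both energies, and the switches they cross lie outside $\Omega_k$ for both. They therefore cross at least $\nu_k(D-73L_k)\ge\nu_{k+1}D$ common switches of stage $k+1$. Now sum over the segments.
\end{proof}

\subsection{Bad points are rare}

\begin{proposition}\label{pr:msa}
For all $x\in\dZ^d$, $z\in\cU$ and $k\ge0$, we have $\dP(x\in\cB_k(z))\le\varepsilon_k:=L_0^{-2^k}$.
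\end{proposition}

Since $\log L_k=(3/2)^k\log L_0$, this decays faster than any power of $L_k$.

\begin{proof}
\emph{Stage $0$.} By Proposition \ref{pr:links} and Lemma \ref{le:regular}, each of the first two reasons for being $0$-bad has probability at most $\frac13L_0^{-10d}$. Suppose that neither applies, but the block $T$ of $x$ is not rigid. Take $\psi$ as in \eqref{eq:witness} and a port of $\partial T$ where $|\psi|=1$.

Blocks between consecutive cuts of a link are rigid. So, up to symmetry, this port is $a_j$, where $g_j$ is the first cut of some link $W$. This link has at least $3J/20$ clean switches $g_{i_1},g_{i_2},\dots$ with $J/4\ge i_1>i_2>\cdots$. The blocks $T_{i_1j},T_{i_2i_1},\dots$ are rigid subsets of $T$. An ascent never returns to a block, so it runs through them in this order. This gives $|\psi(a_{i_1})|\ge K$ and $|\psi(a_{i_{s+1}})|\ge K|\psi(a_{i_s})|$. Since $K^{J/10}>(3L_0)^d$, the ports $a_{i_s}$ with $J/20<s\le J/10$ satisfy the conditions of Lemma \ref{le:tuning}.

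Fix $W$, its first and last cuts, and this sequence of ports. Then $T$ is the block of $x$ for these two cuts and the cuts of the other links, so it is determined without the types in $W$. By Lemma \ref{le:tuning} and a union bound, the probability of this case is at most
\[
(3L_0)^d\cdot J^2\cdot2\cdot4^J\cdot N^{-J/20}\le\tfrac13L_0^{-10d}.
\]

\emph{Stage $k+1$.} Suppose that (a) fails and that the $\cC_{k+1}$-block $T\subset\Lambda_{28L_k}(x)$ of $x$ is not rigid. Take $\psi$ as in \eqref{eq:witness}, and run an ascent through the $\cC_k$-blocks of $T$. It starts on $\partial T$, at distance more than $9L_k$ from $\cB_k$. It ends in a non-rigid block, hence in $\cB_k$.

Apply Lemma \ref{le:paths}(i) twice: from the start of the ascent, and from its first vertex within $5L_k$ of $\cB_k$. The first application shows that $|\psi|$ has reached $K^{n_k}>(60L_k)^{d/2}$ at the arrival ports before the second begins. The second then gives a $k$-pattern $P\subset T$, within $6L_k$ of $\cB_k$, that satisfies the conditions of Lemma \ref{le:tuning}.

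Let $\Omega$ be the union of the cubes of $\Omega_k$ that meet $\Lambda_{40L_k}(x)$. It takes at most $C$ values. The set $T$ is the block of $x$ for the cuts of $\cC_k$ outside $\Omega$, and $P$ is at distance more than $3L_k$ from the complement of $\Omega$. For fixed $\Omega$ and $P$ at such a distance, Lemma \ref{le:local} shows that this block does not depend on the types in $P$. By Lemma \ref{le:tuning} and \eqref{eq:count}, the probability of this case is at most
\[
C(60L_k)^d\,e^{CJ2^k}N^{-n_k}\le L_0^{-10d\cdot2^{k+1}}.
\]

Finally, points at distance more than $5L_k$ are $k$-bad independently. So a bound $L_0^{-P_k2^k}$ at stage $k$, with $P_k\le10d$, gives at stage $k+1$ the bound
\[
2(3L_{k+1})^{2d}L_0^{-P_k2^{k+1}}\le L_0^{-P_{k+1}2^{k+1}},\qquad P_{k+1}=P_k-3d(3/4)^{k+1}.
\]
Starting from $P_0=10d$, we get $P_k\ge d$ for all $k$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

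Constants may now depend on $n$, but not on $k$ or on the energy.

We will use the following observation. The matrix $H_S(z)$ of a finite block $S$ is a Schur complement of $\tilde A-z$. Here $\tilde A$ is the adjacency matrix of the finite graph obtained by restoring the side combs and inner barriers of $S$, and attaching a private copy of the barrier to each port of $\partial S$. Hence $G_S=H_S^{-1}$ is a submatrix of $(\tilde A-z)^{-1}$. If $S$ is rigid at $z$ and $\Ima z>0$, the resolvent identity gives, for $q\in\partial S$,
\begin{equation}\label{eq:ward}
\|G_S(z)\delta_q\|_2^2\le\frac{\Ima G_S(z)(q,q)}{\Ima z}\le\frac{K(z)}{\Ima z}.
\end{equation}

\subsection{All energies at once}

Counting intervals of bad energies is a known way to leave the fixed energy setting; compare \cite{ETV}. The version below needs no lower bound on the lengths of the intervals.

\begin{lemma}\label{le:twobox}
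The set $U$ can be divided into at most $L_k^C$ points and open intervals, determined by the variables in $\Lambda_{2L_k}(x)$, on each of which either $x$ is always $k$-bad, or $x$ is always $k$-good with the same $\cC_k$-block. Moreover, if $|x-x'|>5L_k$, then
\[
\dP\big(x,x'\in\cB_k(E)\text{ for some }E\in U\big)\le L_k^C\varepsilon_k.
\]
\end{lemma}

\begin{proof}
For a fixed block $S$ of diameter at most $L_k$, the entries of $G_S(E)$ are rational functions of degree at most $L_k^C$. On each side of $0$, so is $K(E)$. Away from the eigenvalues of $\tilde A$, rigidity means that $\sum_{q'\in\partial S}|G_S(q,q')|\le K$ for all $q\in\partial S$. Splitting at these eigenvalues and at the zeros of the entries, we see that rigidity changes at most $L_k^C$ times. Resonance of a port is a union of at most $J$ semialgebraic conditions on $K$ and four such entries, so it changes at most $C$ times.

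Let $\beta_k$ bound the number of changes of all objects of stages up to $k$ attached to one point. On an interval where these objects are constant throughout $\Lambda_{L_{k+1}}(x)$, only the rigidity of one given block remains to be tested. Hence $\beta_{k+1}\le L_{k+1}^C\beta_k$, and so $\beta_k\le L_k^{C'}$.

If the sets of bad energies of $x$ and $x'$ intersect, the intersection contains $E_0$ or an interval $(E_0,E_0+\epsilon)$, where $E_0$ is an endpoint in the division for one of the two points. Condition on the variables near that point. The other point is then bad at $E_0$ with probability at most $\varepsilon_k$. By Fatou's lemma, it is bad on some $(E_0,E_0+\epsilon)$ with probability at most $\varepsilon_k$.
\end{proof}

\subsection{The interior of a block}

Rigidity controls solutions only at ports. To look inside a block we test the rest of the lattice at the complex resonances of that block.

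For a finite block $T$, let $T^+$ be $T$ together with its side combs and the barriers of its uncut switches. Let $A_{T^+}$ be the restriction of $A$ to $T^+$, and set
\[
M_T=A_{T^+}+i\mathbf 1_{\partial T}.
\]
Let $\mathcal Z_k(y)$ be the set of $z\in\cU$ with $\Ima z>0$ that are eigenvalues of some $M_T$. Here $T$ ranges over the $\cC_k(E)$-blocks of the $k$-good vertices of $\Lambda_\ell(y)$, for all $E\in U$. By Lemma \ref{le:twobox}, this set has at most $L_k^C$ elements and is determined in $\Lambda_{3L_k}(y)$.

Let $\mathcal E_k(y)$ be the event that, for all $z\in\mathcal Z_k(y)$ and all $j\ge k$, no $u\in\cB_j(z)$ satisfies $5L_j<|u-y|\le10^5L_{j+1}$. By independence and Proposition \ref{pr:msa},
\begin{equation}\label{eq:Ek}
1-\dP(\mathcal E_k(y))\le\sum_{j\ge k}L_j^C\varepsilon_j.
\end{equation}

\begin{lemma}\label{le:inside}
Let $k$ be large and $10^3L_k\le R<10^3L_{k+1}$, and assume $\mathcal E_k(y)$. Let $E\in U$ be such that $\Lambda_R(y)\cap\cB_k(E)=\emptyset$. Suppose that $A\psi=E\psi$, that $|\psi(u)|\le(1+|u-y|)^{d+1}$ for all $u$, and that $\psi$ is orthogonal to every eigenfunction of $A$ supported in $\Lambda_R(y)$. Then $|\psi(y)|\le e^{-cR}$.
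\end{lemma}

\begin{proof}
Write $K=K(E)$. The entries of the resolvents $G_w$ of our combs are rational functions with no pole in $\cU$. So there is a disc $\mathcal D\subset\cU$, with centre $E$ and radius $K^{-C}$, on which these entries and their derivatives are at most $K^C$, and on which $K(z)\le K^2$. In particular, on the combs of a switch, $|\psi|$ is at most $K^C$ times its maximum on the two ports. It thus suffices to bound $\psi$ on the $\cC_k(E)$-block $T$ of a vertex of $\cV\cap\Lambda_\ell(y)$.

Let $\mathsf a$ be the maximum of $|\psi|$ over the ports of $\cC_k(E)$ in $\Lambda_{30L_k}(y)$. We may assume that $\mathsf a>0$, since otherwise Step 3 below gives $\psi=0$ on $T$.

\medskip\noindent\emph{Step 1: an ascent at energy $E$.}
Let $z=E$ or $z\in\mathcal Z_k(y)$. Start an ascent through $\cC_k(E)$-blocks at a port where $\mathsf a$ is attained. It leaves $\Lambda_{R/2}(y)$. Consider its part between its last visit to $\Lambda_{30L_k}(y)$ before this exit and the exit itself. This part is $k$-good for both $E$ and $z$. By Lemma \ref{le:paths}(ii) it crosses at least $\nu R/4$ common cuts. Looking at the last of them, we find
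\begin{equation}\label{eq:step1}
\mathsf a\le K^{-\nu R/4}\max\{|\psi(q)|:\ q\text{ a port of }\cC_k(z),\ 29L_k<|q-y|\le R\}.
\end{equation}
Taking $z=E$ gives $\mathsf a\le K^{-\nu R/5}$.

\medskip\noindent\emph{Step 2: a maximum principle at energy $z$.}
We claim that for $z\in\mathcal Z_k(y)\cap\mathcal D$,
\begin{equation}\label{eq:step2}
\mathsf a\le K^{C-\nu R/5}\,\frac{|E-z|}{\sqrt{\Ima z}}.
\end{equation}
Define a set of cuts $\cC^*$ as follows. A switch at distance $r$ from $y$ belongs to $\cC^*$ if it belongs to $\cC_j(z)$, where $j\ge k$ is the least index with $r<10^4L_{j+1}$. On $\mathcal E_k(y)$, the sets $\cC_j(z)$ and $\cC_{j+1}(z)$ agree at distances between $20L_j$ and $5\cdot10^4L_{j+1}$ from $y$. So the $\cC^*$-block of any vertex $u$ with $|u-y|>6L_k$ is the $\cC_j(z)$-block of a $j$-good vertex. It is rigid at $z$ and lies within $|u-y|/100$ of $u$.

Let $D$ be the set of vertices that can be joined to the complement of $\Lambda_{20L_k}(y)$ without crossing a switch of $\cC_k(E)\cap\cC_k(z)$ located in $\Lambda_{21L_k}(y)$. It is a union of $\cC^*$-blocks. By Lemma \ref{le:paths}(ii), it is disjoint from $\Lambda_{10L_k}(y)$. Put $h(u)=(1+|u-y|)^{2d+1}$ and
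\[
\Theta=\sup\{|\psi(q)|/h(q):\ q\in D\text{ a port of }\cC^*\}\le1.
\]
By \eqref{eq:step1}, $\mathsf a\le K^{-\nu R/5}\Theta$. Let $S\subset D$ be a $\cC^*$-block and $q\in\partial S$. For each $q'\in\partial S$, either $\bar q'\in D$, or $|\psi(\bar q')|\le\mathsf a\le\Theta$. In both cases $|\psi(\bar q')|\le2^{2d+1}\Theta h(q)$.

Since $H(E)\psi=0$, we have $H_S(z)\psi=f+f_1$ on $S$. Here $f(q')=-t(z)\psi(\bar q')$ on $\partial S$, and $f=0$ elsewhere. The term $f_1$ is the restriction of $(H(z)-H(E))\psi$ to $S$, so $\|f_1\|_2\le K^C|E-z|h(q)$. Use rigidity for $f$ and \eqref{eq:ward} for $f_1$:
\[
|\psi(q)|\le\frac{2^{2d+1}}{K(z)}\,\Theta h(q)+K^C\frac{|E-z|}{\sqrt{\Ima z}}\,h(q).
\]
Since $K(z)\ge2^n\ge2^{2d+2}$, taking the supremum over $q$ gives $\Theta\le2K^C|E-z|/\sqrt{\Ima z}$. This proves \eqref{eq:step2}.

\medskip\noindent\emph{Step 3: a trace identity.}
Let $\cK\subset\ell^2(T^+)$ be spanned by the eigenvectors of $A_{T^+}$ that vanish on $\partial T$. These are eigenfunctions of $A$, so the restriction of $\psi$ to $T^+$ lies in $\cK^\perp$. The space $\cK^\perp$ is invariant under $M_T$ and contains $\delta_q$ for $q\in\partial T$. The eigenvalues $z_j$ of $M_T$ on $\cK^\perp$ have positive imaginary part, because an eigenvector with real eigenvalue vanishes on $\partial T$.

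Let $G$ be the inverse of $M_T-E$ on $\cK^\perp$. From $G-G^*=-2i\,G\mathbf 1_{\partial T}G^*$ we get
\[
\|G\mathbf 1_{\partial T}\|_{\mathrm{HS}}^2=-\Ima\operatorname{tr}G=\sum_j\frac{\Ima z_j}{|E-z_j|^2}.
\]
The vector $(M_T-E)\psi$ is supported on $\partial T$, and its entries are at most $K^C\mathsf a$. Therefore
\[
\sum_{u\in T^+}|\psi(u)|^2\le K^C|\partial T|\sum_j\mathsf a^2\frac{\Ima z_j}{|E-z_j|^2}.
\]
Each term of the last sum is at most $K^{C-2\nu R/5}$. For $z_j\in\mathcal D$ this is \eqref{eq:step2}. For the others it follows from Step 1 and $\Ima z_j/|E-z_j|^2\le1/|E-z_j|\le K^C$. There are at most $L_k^C$ terms, while $K\ge2$ and $R\ge L_k$. The lemma follows.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $p_*$ be the smallest of the values given by Proposition \ref{pr:links} for the finitely many regimes. We may assume that $R=|x-y|/3$ is large. Fix a regime, and choose $k$ with $10^3L_k\le R<10^3L_{k+1}$. Consider the event that $\mathcal E_k(x)$ and $\mathcal E_k(y)$ hold and that, for every $E\in U$, one of $\Lambda_R(x)$ and $\Lambda_R(y)$ avoids $\cB_k(E)$. By Lemma \ref{le:twobox} and \eqref{eq:Ek}, its complement has probability $O(R^{-M})$ for every $M$. We work on this event.

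Let $\psi_E(u)=\frac{d\mu_{u,x}}{d\mu_{x,x}}(E)$. For $\mu_{x,x}$-almost every $E$ we have $A\psi_E=E\psi_E$. If $\chi$ is an eigenfunction supported in $\Lambda_R(y)$, then $\chi(x)=0$, so the measure $\langle\chi,\mathbf 1_\cdot(A)\delta_x\rangle$ vanishes. Such $\chi$ span a space of finite dimension, so for almost every $E$ the function $\psi_E$ is orthogonal to all of them.

Let $U_y$ be the set of $E\in U$ for which $\Lambda_R(y)$ avoids $\cB_k(E)$. Applying Lemma \ref{le:inside} to a multiple of $\psi_E$, we get
\[
|\mu_{x,y}|(U_y)=\int_{U_y}|\psi_E(y)|\,d\mu_{x,x}\le e^{-cR}\sum_u\frac{\int|\psi_E(u)|\,d\mu_{x,x}}{(1+|u-y|)^{d+1}}\le Ce^{-cR},
\]
because $\int|\psi_E(u)|\,d\mu_{x,x}=Q(u,x)\le1$. Exchanging $x$ and $y$ gives the same bound on $U\setminus U_y$. Summing over the regimes bounds $|\mu_{x,y}|(\dR\setminus\{0\})$.

It remains to treat $E=0$. In the regime around $0$, the barrier contains two adjacent vertices that both carry a leaf. Every element of $\ker A$ vanishes at these two vertices, and this stays true if the edge between them is deleted. So deleting one such edge in every switch does not change the kernel. On our event, Lemma \ref{le:paths}(i), used at any one energy in $U$, shows that every open path from $x$ to $y$ crosses a switch. After the deletions, $x$ and $y$ therefore lie in different components, and $\mu_{x,y}(\{0\})=0$.
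\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
We have $|\langle\delta_y,e^{-i\tau A}\delta_x\rangle|\le Q(x,y)$. By Theorem \ref{th:main}, $\dE\,Q(x,y)^2$ decays faster than any power of $|x-y|$, which gives (ii).

By the Borel--Cantelli lemma, almost surely $Q(x,y)\le C_xe^{-c|y|}$ for all $x,y$, with finite random constants $C_x$. By the RAGE theorem \cite[Chapter 2]{AW}, every $\delta_x$ then belongs to the pure point subspace. For an eigenvalue $E$, the vectors $\mathbf 1_{\{E\}}(A)\delta_x$ span a dense subspace of the eigenspace, and they are bounded by $Q(x,\cdot)$. The Gram--Schmidt procedure turns them into an orthonormal basis of exponentially decaying eigenfunctions. Finally, for $p<p_c$ all clusters are finite, so $p_q\ge p_*>p_c$.
\end{proof}

\end{document}
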